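\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\OO}{O}

\title[An Anderson transition in dimension two and below]{An Anderson transition for random block Schr\"odinger operators on planar graphs of dimension at most two}
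\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random block Schr\"odinger operators $H=\lambda\Psi+V$ with nearest-neighbor hopping and i.i.d.\ Cauchy blocks of a fixed size $4W$, on a family of infinite self-similar planar graphs. These graphs are recurrent, have degrees at most four, and have volume growth exponent $2$ or slightly less than $2$. We prove that the phase diagram depends on the symmetry class. In the orthogonal and unitary classes, the spectrum is pure point for all $W$ and $\lambda$. In the symplectic class, there is an Anderson transition. The spectrum is pure point where the conductance $G\asymp W\lambda^2$ of one edge is small, and it is purely singular continuous where $G\gg(\log W)^4$. In the latter phase the conductance stays of order at least $\sqrt G$ on all scales, although Ohm's law would send it to zero. This establishes, for these graphs, the delocalization by weak anti-localization predicted by Hikami, Larkin and Nagaoka. The corresponding problem on $\Z^2$ remains open.
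\end{abstract}

\maketitle

\section{Introduction}

A quantum particle in a random medium is either trapped or able to escape, and the change from one behavior to the other is the Anderson transition \cite{And}. The scaling theory \cite{AALR} gives dimension two a special role. There, Ohm's law makes the conductance of a square independent of its size, so the large-scale behavior is decided by a small interference correction. In the orthogonal and unitary symmetry classes this correction is negative, and localization is expected at every disorder, apart from quantum Hall critical points. Hikami, Larkin and Nagaoka \cite{HLN} found that it is positive in the symplectic class, which describes spin-orbit scattering. This effect, \emph{weak anti-localization}, is expected to produce a delocalized phase in two dimensions. Numerical studies of fractals suggest that the phase survives slightly below two dimensions, with a conductance that converges to a finite value \cite{ASO,SA}.

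The rigorous theory has advanced quickly. In one dimension, the localization length of random band matrices and block Anderson models is now understood \cite{YY,Dro,Yin}. Two recent preprints on the real Anderson model announce absolutely continuous spectrum at weak disorder in $d\ge3$ \cite{OA1} and pure point spectrum at every disorder in $d=2$ \cite{OA2}. For two-dimensional random block Schr\"odinger operators (RBSOs) with GUE blocks of dimension $W^2$, Truong, Yang and Yin \cite{TYY} proved delocalization for $\lambda\gg W^{-1}$ on tori of side $L\le W^C$, while localization for $\lambda\ll W^{-1}$ was proved in \cite{PSSS}. For two-dimensional band matrices, delocalization is known up to $L=\exp(W^{1-\varepsilon})$ \cite{DYYY,LY}. These delocalization results concern the unitary class, so the regime they describe should disappear when $L\to\infty$ at fixed $W$. A two-dimensional transition that survives this limit has to be sought in the symplectic class.

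The known infinite-volume delocalization results for random operators in low dimension rely on other mechanisms. Topology forces delocalization at some energies in the quantum Hall effect \cite{GKS}, and it protects one channel of certain quasi-one-dimensional Dirac operators \cite{SS}. Sadel \cite{Sad} found a transition from pure point to singular continuous spectrum on antitrees of quadratic growth. Those graphs have unbounded degrees, and the effective disorder tends to zero at infinity. We know of no proof that weak anti-localization produces a delocalized phase.

In this paper, we give such a proof for RBSOs with i.i.d.\ blocks of fixed size on planar, recurrent graphs of bounded degree and dimension at most two. We also show that the orthogonal and unitary models on the same graphs are always localized, so the transition is caused by the symmetry class alone. This falls short of the conjecture on $\Z^2$. Our graphs are hierarchical, in the spirit of the Migdal--Kadanoff approximation \cite{Sha}, and our blocks are Cauchy rather than Gaussian. The proof uses both features.

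\subsection{The model}

\begin{definition}[Graphs]\label{def:graph}
Fix $n\in\{2,3,\ldots\}\cup\{\infty\}$. A level $k\ge0$ is \emph{thin} if $n<\infty$ divides $k+1$, and \emph{thick} otherwise. Let $\GG_0$ be one edge with a free left end and a free right end. A \emph{bundle} $\mathbb B_k$ consists of two disjoint copies of $\GG_k$ if $k$ is thick, and of one copy if $k$ is thin. We build $\GG_{k+1}$ from two bundles, three new vertices and two new edges, in the order
\begin{equation}\label{eq:graph}
\text{edge},\quad x_-,\quad\mathbb B_k,\quad x_0,\quad\mathbb B_k,\quad x_+,\quad\text{edge}.
\end{equation}
The free ends of each piece are attached to the adjacent vertices in this list. The outer ends of the two new edges are the free ends of $\GG_{k+1}$.

For each $k$, choose one of the copies of $\GG_k$ in $\GG_{k+1}$. This gives an increasing sequence $\Lambda_1\subset\Lambda_2\subset\cdots$ with $\Lambda_k\cong\GG_k$, and we let $\GG$ be its union. We assume that, for some $\ell(k)=k-o(k)$ and all large $k$, both a left and a right bundle are chosen among the levels $\ell(k),\ldots,k-1$.
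\end{definition}

The last assumption holds if the two sides alternate. It also holds almost surely for independent uniform choices, which give the graph seen from a typical vertex of $\GG_k$ as $k\to\infty$. It has the following consequence:
\begin{equation}\label{eq:sep}
\text{every path from $\Lambda_{\ell(k)}$ to the outside of $\Lambda_k$ traverses another copy of $\GG_{\ell(k)}$.}
\end{equation}
The graph $\GG$ is planar and its degrees are at most $4$. The distance between the ends of $\GG_k$ is $3\cdot2^k-2$, and $\GG_k$ has $\asymp2^{k(2-1/n)}$ vertices. Hence a ball of radius $r$ around a fixed vertex has volume $r^{d+o(1)}$ with
\[d=2-1/n .\]
The graph is recurrent, because it has infinitely many disjoint cutsets of two edges. For $n=\infty$, the resistance between the ends of $\GG_k$ is $2k+1$. It is thus logarithmic in the distance, as between two points of $\Z^2$.

Next, fix $\beta\in\{1,2,4\}$ and $W\ge1$, with $W$ even if $\beta=4$, and let $M=4W$. Put $X^\#=X^\top$ for $\beta=1$, and $X^\#=JX^\top J^{-1}$ for $\beta=4$, where $J$ is a direct sum of copies of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $\fM$ be the space of complex $M\times M$ matrices with $X=X^\#$ if $\beta\in\{1,4\}$, and of all complex $M\times M$ matrices if $\beta=2$. The \emph{circular ensemble} is the Haar measure on $U(M)$ for $\beta=2$. For $\beta\in\{1,4\}$, it is the unique law on the unitary elements of $\fM$ that is invariant under $U\mapsto O^\#UO$ for all $O\in U(M)$. In each case it is invariant under $U\mapsto e^{\ii\theta}U$.

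\begin{definition}[Random block Schr\"odinger operators]\label{def:H}
Split the space $\C^M$ at each vertex into four \emph{ports} $\C^W$. Assign to each edge one port at each of its endpoints, using each port at most once. Let $\Psi$ exchange the two ports of every edge and vanish on the unused ports. For $\lambda>0$, define on $\ell^2(\GG;\C^M)$
\[
H=\lambda\Psi+V,\qquad V=\bigoplus_xV_x,\qquad V_x=-\ii(1-U_x)(1+U_x)^{-1},
\]
where the $U_x$ are i.i.d.\ from the circular ensemble.
\end{definition}

The law of $V_x$ is the Cauchy, or Lorentzian, ensemble \cite{Bro}. It has a positive continuous density on the Hermitian elements of $\fM$, and it is the matrix version of the potential in the Lloyd model. The operator $H$ is self-adjoint on the domain of $V$. Our results are stated in terms of the conductance of one edge at energy $E$,
\begin{equation}\label{eq:G}
G\equiv G(E):=\frac{4\lambda^2W}{(1+(E-\lambda)^2)(1+(E+\lambda)^2)}\le W .
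\end{equation}

\subsection{Overview of the main results}
\begin{itemize}
\item \textbf{Anderson transition} (Theorem \ref{thm:AT}). For $\beta=4$, the spectrum is pure point where $G\ll1$. For $d$ equal or close to $2$, it is continuous where $G\gg(\log W)^4$.
\item \textbf{Absence of a transition} (Theorem \ref{thm:loc}). For $\beta\in\{1,2\}$, the spectrum is always pure point.
\item \textbf{Conductance} (Theorem \ref{thm:cond}). For $\beta=4$, $d=2$ and large $G$, the conductance of $\GG_k$ settles near $\sqrt{G/12}$ as $k\to\infty$.
\end{itemize}

\subsection{New ideas}
The graph is designed so that the renormalization step involves only a bounded number of independent pieces. The new vertices $x_\pm$ give each piece fresh terminals, at the price of an Ohmic resistance $2/G$. The middle vertex $x_0$ contributes the interference correction. For $\beta=4$ and $n=\infty$, the mean conductance $\mu_k$ of $\GG_k$ then eventually satisfies
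\[
\mu_{k+1}\approx\mu_k+\frac16-\frac{2\mu_k^2}{G},
\]
and this recursion has a stable fixed point at $\sqrt{G/12}$. Rare insulating regions exist on every scale. The parallel copies bypass them, which we capture by a contraction in $L^4$.

The analytic input is a law for two scatterers joined through one random block (Lemma \ref{lem:series}). Its leading terms were derived by Brouwer and Beenakker \cite{BB} through a diagrammatic expansion. We need error bounds that depend only on the total conductance, and not on the number of channels or on the transmission eigenvalues, since these are random outputs of the previous step. To obtain them, we realize the block as the exit point of the invariant Brownian motion on a classical domain \cite{Hua} and construct Lyapunov functions. This flow is a matrix form of the DMPK equation \cite{Dor,MPK}. Replacing artificial damping by randomness step by step is also a main idea of \cite{OA1}.

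To pass from conductances to the spectrum, we show that the flux from a point source decays more slowly than a small power of the distance. A square-summable solution would make this flux summable over spheres. Finally, for $\beta=2$ we prove by a character expansion that interference never increases the mean conductance.

\medskip
\noindent\textbf{Organization and notation.} Section \ref{sec:main} states the main results, and Section \ref{sec:tools} collects the tools. Section \ref{sec:proof} proves the main results using Lemma \ref{lem:series}. That lemma is proved in Section \ref{sec:flow} and Appendix \ref{app}. The letters $c,C$ denote positive absolute constants unless stated otherwise. We write $\|X\|_j=(\E|X|^j)^{1/j}$ for a random variable $X$, and $\log^-x=\max(-\log x,0)$. All traces are complex traces.

\section{Main results}\label{sec:main}

\begin{theorem}[Anderson transition]\label{thm:AT}
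There are absolute constants $c_0,C_0>0$ such that the following holds almost surely for $\beta=4$. The spectrum of $H$ is $\R$, and:
\begin{enumerate}
\item[(i)] it is pure point in $\{E:G(E)<c_0\}$;
\item[(ii)] if $n\ge3\sqrt W$, it is purely singular continuous in $\{E:G(E)>C_0(\log M)^4\}$.
\end{enumerate}
\end{theorem}

Fix a large $W$, and take $n=\infty$ or any finite $n\ge3\sqrt W$. For $\lambda=1$ we have $G=4W/(E^4+4)$. So one and the same operator has continuous spectrum for $|E|\le cW^{1/4}/\log W$ and pure point spectrum for $|E|\ge CW^{1/4}$. For bounded $E$ and $\lambda\le1$, we have $G\asymp W\lambda^2$. Up to a logarithm, the transition therefore occurs when $\lambda^{-2}$ is of the order of the block dimension, which is the threshold found in finite volume in \cite{TYY,PSSS}. By the RAGE theorem, a state with energy in the set in (ii) leaves every finite region in the time-averaged sense.

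\begin{theorem}[Localization in the other classes]\label{thm:loc}
Let $\beta\in\{1,2\}$. For all $n$, $W$ and $\lambda$, the spectrum of $H$ is almost surely pure point.
\end{theorem}

Both theorems rest on estimates for the Landauer conductance $g_k$ of $\GG_k$ at energy $E$, defined in Section \ref{sec:scat}. It satisfies $g_0=G$.

\begin{theorem}[Conductance]\label{thm:cond}
Fix $E\in\R$.
\begin{enumerate}
\item[(i)] Let $\beta=4$, $n\ge3\sqrt W$ and $G\ge C_0$. Then for all $k$,
\[
\E g_k\ge\sqrt G/12,\qquad\|g_k-\E g_k\|_4\le C\log G .
\]
If $n=\infty$, then $\limsup_{k\to\infty}\big|12(\E g_k)^2/G-1\big|\le CG^{-c}$.
\item[(ii)] Let $\beta\in\{1,2\}$, or let $\beta=4$ and $G<c_0$. Then for some $k_0\le C(1+G)$,
\[
\E g_k^{1/4}\le\exp(-2^{k-k_0})\qquad\text{for all }k\ge k_0 .
\]
\end{enumerate}
\end{theorem}

\section{Main tools}\label{sec:tools}

\subsection{Scattering formulation}\label{sec:scat}
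Fix $E\in\R$, and put $T=\lambda\Psi-E$, $U=\bigoplus_xU_x$ and $S=-(T+\ii)(T-\ii)^{-1}$. Since $V(1+U)=-\ii(1-U)$, the substitution $\psi=(1+U)f$ is a bijection between the $\ell^2$ solutions of $(H-E)\psi=u$ and the $\ell^2$ solutions of
\begin{equation}\label{eq:amp}
f=SUf+(T-\ii)^{-1}u .
\end{equation}
Here $f_x$ is the wave entering the vertex $x$, and $U_xf_x$ is the wave leaving it. The unitary operator $S$ is a direct sum over the edges and the unused ports. An edge transmits each of its $W$ channels with the same amplitude, whose squared modulus is $G/W$.

Let $\Omega$ be a finite set of vertices that contains the support of $u$. Let $U^\Omega$ equal $U$ on $\Omega$ and $0$ elsewhere, and let $f^\Omega$ solve \eqref{eq:amp} with $U^\Omega$ in place of $U$. This is a finite linear system. It is almost surely invertible, because $\det(1-zSU^\Omega)$ is a nonzero polynomial in $z$ and the law of $U^\Omega$ is invariant under phases. The same remark applies to all inverses below.

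Let $\partial\Omega$ be the set of ports outside $\Omega$ that are joined to $\Omega$ by an edge. We define the \emph{outgoing wave} and the \emph{flux} by
\[
\Phi_\Omega:=f^\Omega|_{\partial\Omega},\qquad F_\Omega:=\|\Phi_\Omega\|^2 .
\]
Eliminating the amplitudes in $\Omega$ shows that every solution of \eqref{eq:amp} satisfies
\begin{equation}\label{eq:SOmega}
f|_{\partial\Omega}=S_\Omega\,(Uf)|_{\partial\Omega}+\Phi_\Omega .
\end{equation}
The \emph{scattering matrix} $S_\Omega$ is unitary and depends only on the blocks in $\Omega$. For $\beta\in\{1,4\}$, it satisfies $S_\Omega^\#=S_\Omega$.

A \emph{scatterer} is such a matrix whose ports are divided into left and right ports. Its \emph{transmission eigenvalues} $\tau_i\in[0,1]$ are the squared singular values of the block that maps left to right. By unitarity, the opposite block has the same nonzero singular values. We put
\[
g=\sum_i\tau_i,\qquad h=\sum_i\tau_i^2\le g ,
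\]
and call $g$ the \emph{conductance}. For $\GG_k$, we denote these quantities by $g_k$ and $h_k$. Both are additive over the copies in a bundle.

\begin{lemma}\label{lem:flux}
Let $u$ be a coordinate vector at a vertex $o$, and let $o\in\Omega\subset\Omega'$. Then $\E[F_{\Omega'}\,|\,U_x,x\in\Omega]\le F_\Omega$, and $F_\Omega>0$ almost surely.
\end{lemma}
\begin{proof}
For any contraction $U$, equation \eqref{eq:amp} reads $u=T(1+U)f-\ii(1-U)f$. It therefore gives
\[
\im\langle u,(1+U)f\rangle=\|f\|^2-\|Uf\|^2\ge0 .
\]
Apply this to $U^\Omega+z(U^{\Omega'}-U^\Omega)$. The left side is a nonnegative harmonic function of $|z|<1$. Its value at $0$ is $F_\Omega$, and its boundary values have the conditional law of $F_{\Omega'}$ when the phase is uniform. Fatou's lemma gives the first claim.

The vector $\Phi_\Omega$ is a rational function of $(U_x)_{x\in\Omega}\in\fM^\Omega$. The unitary elements form a connected, maximal totally real analytic submanifold of $\fM$. So it suffices to show that this function is not identically zero. Take a path from $o$ to the outside of $\Omega$ that always moves in the same direction, left or right, and whose first edge does not use the port of $u$. Regard the port of $u$ as the entry port at $o$. Put $U_x=0$ off the path. On the path, let $U_x$ be $z$ times the exchange of the entry and exit ports, and zero on the other ports. The lowest-order term in $z$ of the wave at the end of the path is a product of nonzero amplitudes.
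\end{proof}

\subsection{The series law}\label{sec:series}
Consider two scatterers joined through one vertex with block $U$. Let $P_L$ project onto the ports of the vertex that are used by the left scatterer, and let $P_R=1-P_L$. We count unused ports as perfectly reflecting channels of the right scatterer. Let $r\in\fM$ be the reflection matrix of the two scatterers toward the vertex. It is a contraction that commutes with $P_L$. The joined scattering matrix has the form $r'+t'U(1-rU)^{-1}t$, where $tt^*=1-rr^*$ and $t'^*t'=1-r^*r$.

For a contraction $Z\in\fM$, define
\[
D=(1-Z^*Z)^{1/2},\qquad\wt D=(1-ZZ^*)^{1/2},\qquad\cM_Z(U)=Z+\wt DU(1+Z^*U)^{-1}D .
\]
The map $\cM_Z$ sends unitary matrices to unitary matrices. Put $Z_0=-r^*$. By polar decomposition of $t$ and $t'$, the transmission eigenvalues of the joined scatterer are the squared singular values of
\begin{equation}\label{eq:t}
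P_R\cM_{Z_0}(U)P_L=P_R\wt D_0U(1+Z_0^*U)^{-1}D_0P_L ,
\end{equation}
up to zeros. We write $(g',h')$ for the joined scatterer, and $(a,h_a)$ and $(b,h_b)$ for the left and right ones. Thus $a=\tr P_LD_0^2$ and $h_a=\tr P_LD_0^4$, and similarly for $b$ and $h_b$. We put $m=a+b$.

Suppose that the left scatterer contains a source, whose outgoing wave consists of $\phi_0$ away from the vertex and $\phi_1=P_L\phi_1$ toward it. The outgoing wave of the joined system is then
\begin{equation}\label{eq:Phi}
\Phi'=\phi_0+I\wt D_0U(1+Z_0^*U)^{-1}\phi_1 ,
\end{equation}
where $I$ is an isometry with $P_RI^*\phi_0=0$. To make $I$ an isometry, we enlarge the space of outer ports if necessary. Put $F=\|\phi_0\|^2+\|\phi_1\|^2$ and $F'=\|\Phi'\|^2$.

\begin{lemma}[Series law]\label{lem:series}
Fix the two scatterers, with $m>0$, and average over $U$.
\begin{enumerate}
\item[(a)] For all $\beta$, we have $\E g'\le\min(a,b)$ and $\E(g')^{1/4}\le C(ab)^{1/4}$.
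\item[(b)] For $\beta\in\{1,2\}$, we have $\E g'\le ab/m$.
\item[(c)] For $\beta=4$,
\begin{align}
\E g'&=\frac{ab}m+\frac{b^2h_a+a^2h_b}{m^3}+\OO\big((1+m)^{-c}\big),\label{eq:mean}\\
\|g'-ab/m\|_4&\le C\log(2+m),\label{eq:fluct}\\
\E h'&=\frac{2a^2b^2}{m^3}+\frac{b^4h_a+a^4h_b}{m^4}+\OO\big(\log^2(2+m)\big).\label{eq:fano}
\end{align}
\item[(d)] For $\beta=4$,
\begin{align}
\E\log g'&\ge\log a+\log b-\log M-1,\label{eq:logg}\\
\E\log F'&\ge\log F-\frac{C\log M}{\sqrt{1+b}}-\log^-b .\label{eq:logF}
\end{align}
\end{enumerate}
\end{lemma}

The second term in \eqref{eq:mean} is the weak anti-localization correction. The constants do not depend on $M$.

\subsection{Two classical facts}

\begin{lemma}\label{lem:kol}
For a contraction $K$ and matrices $X,X'$ of any finite size,
\[
\int_0^{2\pi}\|X(1-e^{\ii\theta}K)^{-1}X'\|_\HS^{1/2}\,\dd\theta\le C\|X\|_\HS^{1/2}\|X'\|_\HS^{1/2}.
\]
\end{lemma}
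\begin{proof}
The function $\langle v,(1-zK)^{-1}v\rangle$ has nonnegative real part in the unit disc and equals $\|v\|^2$ at $0$. Kolmogorov's inequality and polarization give the claim when $X$ is a row and $X'$ is a column. Apply this case to $\xi^*X$ and $X'\zeta$, where $\xi,\zeta$ are independent standard Gaussian vectors. It remains to note that $\E|\xi^*Y\zeta|^{1/2}\ge c\|Y\|_\HS^{1/2}$ for every $Y$, by comparing the second and fourth moments.
\end{proof}

\begin{lemma}[Simon--Wolff criterion]\label{lem:SW}
Let $\mathcal I\subset\R$ be open. Suppose that for every $E\in\mathcal I$ and every coordinate vector $u$, equation \eqref{eq:amp} almost surely has an $\ell^2$ solution. Then the spectrum of $H$ in $\mathcal I$ is almost surely pure point. If instead \eqref{eq:amp} almost surely has no $\ell^2$ solution for all such $E$ and $u$, then $H$ almost surely has no eigenvalues in $\mathcal I$.
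\end{lemma}
\begin{proof}
Let $\mu_u$ be the spectral measure of $u$. A solution exists if and only if $\int(x-E)^{-2}\dd\mu_u(x)<\infty$. By \cite{SW}, if this integral is finite for almost every $E\in\mathcal I$, then the spectral measure of $u$ for $H+v\,uu^*$ is pure point in $\mathcal I$ for almost every $v\in\R$. If it is infinite for almost every $E\in\mathcal I$, then this measure has no atoms in $\mathcal I$ for almost every $v$. Given the other independent coordinates of $V$, the entry $\langle u,Vu\rangle$ has a law equivalent to Lebesgue measure. So the claim follows from Fubini's theorem.

For $\beta=4$, this entry multiplies the projection onto the span of $u$ and $J\bar u$. Self-duality gives $\langle J\bar u,(H-z)^{-1}u\rangle=0$, so the perturbation still has rank one on the cyclic subspace of $u$.
\end{proof}

\section{Proof of main results}\label{sec:proof}

We pass from $\GG_k$ to $\GG_{k+1}$ in three steps. We first join the two bundles through $x_0$, and denote the result by $(\wt g,\wt h)$. We then attach the two edges through $x_-$ and $x_+$. In each step, the two scatterers and the block are independent. We write $\mu_k=\E g_k$ and $\eta_k=\E h_k$. By Lemma \ref{lem:series}(a), $\mu_k\le G$. Define
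\[
\omega(x):=\frac{xG}{G+2x},
\]
the Ohmic conductance of $x$ in series with two edges.

\subsection{Proof of Theorem \ref{thm:cond}(ii)}
By Lemma \ref{lem:series}(a) and Jensen's inequality, the last two steps do not increase $\E g^{1/4}$. A bundle has $\E a^{1/4}\le2\E g_k^{1/4}$. Hence, for an absolute constant $C_1\ge1$,
\[
\E g_{k+1}^{1/4}\le C_1\big(\E g_k^{1/4}\big)^2 .
\]
The claim follows once $C_1\E g_{k_0}^{1/4}\le e^{-1}$. If $G<c_0$, this holds with $k_0=0$. For $\beta\in\{1,2\}$, we use Lemma \ref{lem:series}(b) and the fact that $ab/(a+b)$ is concave and increasing. They give $\mu_{k+1}\le\omega(\mu_k)$, so that $\mu_k\le G/(2k+1)$. \qed

\subsection{Proof of Theorem \ref{thm:cond}(i)}
Put $\fl=\log G$, $s_k=\|g_k-\mu_k\|_2$ and $\sigma_k=\|g_k-\mu_k\|_4$. Let $\kappa_k=1$ at thick levels and $\kappa_k=1/2$ at thin levels, and put $\nu_k=\kappa_k\mu_k$. We prove by induction that
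\begin{equation}\label{eq:ind}
\mu_k\ge\sqrt G/12,\qquad s_k\le K_1\fl,\qquad\sigma_k\le K_2\fl ,
\end{equation}
with absolute constants $K_1,K_2$, provided $G$ is large. This is clear for $k=0$. In all three steps $\E m\le4G$, and hence $\|\log(2+m)\|_4\le C\fl$.

\medskip\noindent\textbf{Step 1: the middle vertex.}
Here $a$ and $b$ are i.i.d.\ with mean $2\nu_k$. Put $\delta_a=a-2\nu_k$ and $\delta_b=b-2\nu_k$. We have $\E\delta_a^2\le2s_k^2$ and $\E\delta_a^4\le2\sigma_k^4+6s_k^4$. We use
\begin{equation}\label{eq:harm}
\frac{ab}m-\nu_k=\frac{\delta_a+\delta_b}4-\frac{(a-b)^2}{4m},\qquad\Big|\frac{ab}m-\nu_k\Big|\le\frac12\max(|\delta_a|,|\delta_b|).
\end{equation}
Since $|a-b|\le m$ and $\P(m\le2\nu_k)\le C\sigma_k^4/\nu_k^4$, we have
\[
\|(a-b)^2/m\|_2\le C\sigma_k^2/\nu_k\le G^{-1/4}.
\]
The second relation in \eqref{eq:harm} gives $\E|ab/m-\nu_k|^4\le\sigma_k^4/4+3s_k^4/4$. Together with \eqref{eq:fluct}, these bounds yield
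\begin{equation}\label{eq:midfluct}
\|\wt g-\nu_k\|_2\le\tfrac12s_k+C\fl,\qquad\|\wt g-\nu_k\|_4\le\tfrac1{\sqrt2}\sigma_k+s_k+C\fl ,
\end{equation}
where $C$ does not depend on $K_1,K_2$.

Using $h_a\le a$ and $h_b\le b$, we also have
\begin{align*}
\frac{b^2h_a+a^2h_b}{m^3}&=\frac{h_a+h_b}{16\nu_k}+\OO\Big(\frac{|\delta_a|+|\delta_b|}{\nu_k}\Big),\\
\frac{2a^2b^2}{m^3}+\frac{b^4h_a+a^4h_b}{m^4}&=\frac m8+\frac{h_a+h_b}{16}+\OO(|a-b|).
\end{align*}
Since $\E h_a=2\kappa_k\eta_k$, the estimates \eqref{eq:mean} and \eqref{eq:fano} give
\[
\E\wt g=\nu_k+\frac{\eta_k}{4\mu_k}+\OO(G^{-c}),\qquad\E\wt h=\frac{\nu_k}2+\frac{\kappa_k\eta_k}4+\OO(\fl^2).
\]

\medskip\noindent\textbf{Step 2: the two edges.}
Now one of the two conductances is $b=G$. The function $a\mapsto aG/(a+G)$ is $1$-Lipschitz, and its second derivative is at most $2/G$ in modulus. The second term in \eqref{eq:mean} is at most $a/G$. The main terms in \eqref{eq:fano} add up to $h_a+\OO(a^2/G)$. Applying Lemma \ref{lem:series}(c) twice, and using $|\omega'(x)-1|\le4x/G$, we obtain
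\begin{align}
\mu_{k+1}&=\omega(\nu_k)+\frac{\eta_k}{4\mu_k}+\OO\Big(\frac{\nu_k}G+G^{-c}\Big),\label{eq:mu}\\
\eta_{k+1}&=\frac{\nu_k}2+\frac{\kappa_k\eta_k}4+\OO\Big(\frac{\nu_k^2}G+\fl^2\Big).\label{eq:eta}
\end{align}
We also obtain $\|g_{k+1}-\omega(\nu_k)\|_j\le\|\wt g-\nu_k\|_j+C\fl$ for $j\in\{2,4\}$, and \eqref{eq:mu} gives $|\mu_{k+1}-\omega(\nu_k)|\le C$. So $s_{k+1}$ and $\sigma_{k+1}$ obey the bounds in \eqref{eq:midfluct}, with a larger $C$ that is still independent of $K_1,K_2$ for large $G$. Choosing first $K_1$ and then $K_2$ large proves the last two bounds in \eqref{eq:ind} at level $k+1$.

\medskip\noindent\textbf{Step 3: the lower bound.}
We claim that
\begin{equation}\label{eq:barrier}
\mu_{k+1}\ge\min\big(\nu_k+0.04,\ \sqrt G/6\big).
\end{equation}
If $\nu_k>\sqrt G/5$, this follows from \eqref{eq:mu}, because $\omega$ is increasing. Otherwise $\mu_k\le0.4\sqrt G$. Then $k\ge1$, and \eqref{eq:mu} at level $k-1$ shows that $\nu_{k-1}\le\sqrt G/2$ and $\mu_k=\nu_{k-1}+\OO(1)$. Hence \eqref{eq:eta} gives $\eta_k\ge0.49\mu_k$. Since $\omega(\nu_k)\ge\nu_k-2\nu_k^2/G\ge\nu_k-0.08$, we get \eqref{eq:barrier} from \eqref{eq:mu}.

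By \eqref{eq:barrier}, thick levels preserve the bound $\mu_k\ge\sqrt G/6$, and a thin level weakens it at most to $\mu_k\ge\sqrt G/12$. Each of the next $n-1\ge3\sqrt G-1$ thick levels gains $0.04$ until $\sqrt G/6$ is reached, so the stronger bound is restored before the next thin level. This completes the proof of \eqref{eq:ind}.

\medskip\noindent\textbf{Step 4: the limit.}
Let $n=\infty$, so that $\nu_k=\mu_k$. If $\mu_k\ge\sqrt G$, then $\mu_k-\omega(\mu_k)\ge2\mu_k^2/(3G)$, and \eqref{eq:mu} gives $\mu_{k+1}\le\mu_k-1/3$. Hence $\mu_k\le\sqrt G+1$ for all large $k$. For these $k$, the difference $e_k=\eta_k-\frac23\mu_k$ satisfies $e_{k+1}=e_k/4+\OO(\fl^2)$. So eventually $e_k=\OO(\fl^2)$, and
\[
\mu_{k+1}=\mu_k+\frac16-\frac{2\mu_k^2}G+\OO(G^{-c}).
\]
The last assertion of the theorem follows. \qed

\subsection{Absence of eigenvalues}\label{sec:cont}
Let $\beta=4$, $n\ge3\sqrt W$ and $G(E)>C_0(\log M)^4$. Let $u$ be a coordinate vector at a vertex $o$. We show that \eqref{eq:amp} almost surely has no $\ell^2$ solution.

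We first control very small conductances. Let $b_k$ be the conductance of a bundle $\mathbb B_k$, and put $\chi_k=\E\log^-g_k$ and $y_k=\E\log^-b_k$. Every conductance is at most $M$, so \eqref{eq:logg} gives
\[
\chi_{k+1}\le2y_k+C\log M,\qquad\chi_0=0 .
\]
At a thin level, $y_k=\chi_k$. At a thick level, the independence of the two copies and Theorem \ref{thm:cond}(i) give
\[
y_k\le\P(g_k<1)\,\chi_k\le G^{-1/2}\chi_k .
\]
No two thin levels are consecutive, so $\sup_k\chi_k\le C\log M$. Since $1/n\le G^{-1/2}$, we get $\sum_{j<k}y_j\le CkG^{-1/2}\log M$. Theorem \ref{thm:cond}(i) also gives $\E(1+b_k)^{-1/2}\le CG^{-1/4}$.

Write $F_k=F_{\Lambda_k}$ and $\cF_k=\sigma(U_x:x\in\Lambda_k)$, and fix $k_0$ with $o\in\Lambda_{k_0}$. We apply \eqref{eq:logF} in each of the three steps from $\Lambda_j$ to $\Lambda_{j+1}$, exchanging left and right when necessary. The scatterer without the source is an independent bundle in the first step, and an edge in the other two. Therefore, if $C_0$ is large,
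\begin{equation}\label{eq:Fk}
\E[\log F_k\,|\,\cF_{k_0}]\ge\log F_{k_0}-CkG^{-1/4}\log M\ge\log F_{k_0}-k/10 .
\end{equation}

Let $\Omega_j$ be the ball of radius $j$ around $o$. Take $k$ large and put $N=2^{\ell(k)}$. By \eqref{eq:sep}, we have $\Lambda_{k_0}\subset\Omega_j\subset\Lambda_k$ for $N/2<j\le N$. Since $F_{k_0}>0$, we may define
\[
X=\frac2N\sum_{N/2<j\le N}\frac{F_{\Omega_j}}{F_{k_0}} .
\]
Lemma \ref{lem:flux} gives $\E[X|\cF_{k_0}]\le1$. By the same lemma and Jensen's inequality, $\E[\log F_{\Omega_j}|\cF_{k_0}]\ge\E[\log F_k|\cF_{k_0}]$. So \eqref{eq:Fk} gives $\E[\log X|\cF_{k_0}]\ge-k/10$, and hence $\E[\log^-X|\cF_{k_0}]\le k/10+1$. For large $k$, it follows that $X\ge e^{-k/4}$ with conditional probability at least $1/2$. Since $Ne^{-k/4}\to\infty$, we conclude that
\[
\P\Big(\sum_jF_{\Omega_j}=\infty\,\Big|\,\cF_{k_0}\Big)\ge\frac12 .
\]
This holds for every large $k_0$. By L\'evy's zero-one law, $\sum_jF_{\Omega_j}=\infty$ almost surely.

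Suppose now that $f\in\ell^2$ solves \eqref{eq:amp}. The sets $\partial\Omega_j$ are disjoint, so \eqref{eq:SOmega} gives
\[
\sum_jF_{\Omega_j}\le2\|f\|^2+2\|Uf\|^2<\infty .
\]
Thus there is almost surely no such solution.

\subsection{Pure point spectrum}\label{sec:pp}
Suppose that the conclusion of Theorem \ref{thm:cond}(ii) holds at $E$. We show that \eqref{eq:amp} almost surely has an $\ell^2$ solution. In this subsection, constants may depend on $W$, $\lambda$ and $E$.

Let $k$ be large and $j=\ell(k)$. Inside $\Lambda_k$, regard every copy of $\GG_j$ as a single edge, equipped with its scattering matrix. By \eqref{eq:SOmega}, the amplitudes of $f^{\Lambda_k}$ on the remaining ports form the vector $R\Phi_{\Lambda_j}$, where $R=(1-\widehat S\widehat U)^{-1}$. Here $\widehat S$ is unitary, and $\widehat U$ consists of the remaining blocks, with zero on the two outer ports.

Let $\widehat S'$ be obtained from $\widehat S$ by deleting the transmission blocks of all copies other than $\Lambda_j$. It is a contraction, and we put $R'=(1-\widehat S'\widehat U)^{-1}$. By \eqref{eq:sep}, $R'\Phi_{\Lambda_j}$ vanishes on the two outer ports. The resolvent identity therefore gives
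\[
F_k\le\|R\|^2\,\|R'\|^2\,F_j\,\max g ,
\]
where the maximum is over at most $4^k$ copies of $\GG_j$.

The matrices have size at most $C4^k$. By Lemma \ref{lem:kol}, phase invariance and the Borel--Cantelli lemma, the norms of $R$, $R'$ and $(1-SU^{\Lambda_k})^{-1}$ are almost surely at most $e^{Ck}$ for large $k$. By Theorem \ref{thm:cond}(ii) and a union bound, $\max g\le\exp(-c2^j)$ for large $k$. The nonnegative supermartingale $F_j$ is almost surely bounded. Hence $F_k\le\exp(-2^{k/2})$ for all large $k$.

Another use of the resolvent identity gives
\[
\|f^{\Lambda_{k+1}}-f^{\Lambda_k}\|\le\|(1-SU^{\Lambda_{k+1}})^{-1}\|\,F_k^{1/2},
\]
which is summable. So $f^{\Lambda_k}$ converges in $\ell^2$, and the limit solves \eqref{eq:amp}.

\begin{proof}[Proof of Theorems \ref{thm:AT} and \ref{thm:loc}]
Section \ref{sec:pp} and Lemma \ref{lem:SW} prove Theorem \ref{thm:loc} and Theorem \ref{thm:AT}(i). Section \ref{sec:cont} and Lemma \ref{lem:SW} show that there are no eigenvalues in the set in Theorem \ref{thm:AT}(ii).

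Infinitely many vertices have an unused port, and a unit vector $u$ in such a port satisfies $\|(H-E)u\|\le\|V_x-E\|$. The $V_x$ are i.i.d.\ with full support. So the spectrum almost surely contains every rational number, and hence equals $\R$.

It remains to exclude absolutely continuous spectrum, which we do as in \cite{SiSp}. Almost surely, there are levels $k_1<k_2<\cdots$ such that the vertices $x_\pm$ of $\Lambda_{k_i}$ satisfy $\|V_{x_\pm}^{-1}\|\le2^{-i}$. Let $H'$ be obtained from $H$ by deleting all edges at these vertices. Then $H'$ is a direct sum of finite matrices. If $P_x$ projects onto the vertex $x$, then $\|P_x(H\pm\ii)^{-1}\|\le(2+\lambda)\|V_x^{-1}\|$, and the same holds for $H'$. Thus $(H-\ii)^{-1}-(H'-\ii)^{-1}$ is trace class. By the Kuroda--Birman theorem, $H$ has no absolutely continuous spectrum.
\end{proof}

\section{Analysis of the flow}\label{sec:flow}

In this section we prove Lemma \ref{lem:series}, except for the case $\beta=2$ of (b). We may assume that $\|Z_0\|<1$. Indeed, in general we replace $Z_0$ by $sZ_0$ and let $s\uparrow1$. The quantities $g'$, $h'$ and $F'$ then converge almost surely, the first two are bounded, and $\E F'\le F$. So all the estimates pass to the limit, the logarithmic ones by Fatou's lemma.

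For part (a), averaging over the phase of $U$ gives $\E\cM_{Z_0}(U)=Z_0$. Since $P_RZ_0P_L=0$, we get
\[
\E g'\le\E\|(\cM_{Z_0}(U)-Z_0)P_L\|_\HS^2=\tr P_L(1-Z_0^*Z_0)=a .
\]
Similarly, $\E g'\le b$. The second bound in (a) is Lemma \ref{lem:kol} applied to \eqref{eq:t}.

\subsection{The stochastic flow}
From now on, $\beta\in\{1,4\}$. Put $\epsilon=1$ for $\beta=1$ and $\epsilon=-1$ for $\beta=4$. Let $B=(\Gamma+\Gamma^\#)/\sqrt2$, where the entries of $\Gamma$ are independent standard complex Brownian motions. Then $\dd B\,X\,\dd B^*=(\tr X+\epsilon X^\#)\dd t$ and $\dd B\,X\,\dd B=0$. Consider the flow
\begin{equation}\label{eq:flow}
\dd Z=\wt D\,\dd B\,D
\end{equation}
started at $Z_0$. It stays in $\fM$, because $D^\#=\wt D$. Write $\Delta=D^2$ and $\wt\Delta=\wt D^2=\Delta^\#$. From now on $m=m_t=\tr\Delta$, so that $m_0=a+b$. We also put $q=\tr\Delta^2$ and $q_3=\tr\Delta^3$. Using $Z^*\wt D=DZ^*$, we find
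\begin{align}
\dd Z\,X\,\dd Z^*&=\big(\wt\Delta\tr(X\Delta)+\epsilon\wt\Delta X^\#\wt\Delta\big)\dd t,\qquad
\dd Z^*X\,\dd Z=\big(\Delta\tr(X\wt\Delta)+\epsilon\Delta X^\#\Delta\big)\dd t,\label{eq:ito}\\
\dd\Delta&=-(\dd Z^*Z+Z^*\dd Z)-(m\Delta+\epsilon\Delta^2)\dd t .\label{eq:dDelta}
\end{align}
By \eqref{eq:dDelta}, the process $\log\det\Delta$ has bounded drift and diffusion coefficients. Hence $\|Z_t\|<1$ for all $t$.

For a function $f$ of $Z_t$, let $\cL f$ be its drift and $[f]$ the rate of its quadratic variation. The martingale differential $2\re\tr(X\dd Z)$ has rate $\|X'+X'^\#\|_\HS^2\le4\|X'\|_\HS^2$, where $X'=DX\wt D$. For a fixed Hermitian matrix $A=A^\#$ with $\|A\|\le1$, define
\[
\alpha=\tr A\Delta,\qquad Y=\tr(A\Delta A\Delta)=\|DAD\|_\HS^2,\qquad\cE=\tr A^2-\tr(AZAZ^*).
\]
Replacing $\Delta$ by $\wt\Delta$ does not change $\alpha$ or $Y$. We have
\[
|\alpha|\le m,\qquad Y\le q\le\min(m,m^2),\qquad|\tr A\Delta^2|\le\sqrt{Yq}.
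\]
It\^o's formula gives
\begin{align}
\cL m&=-m^2-\epsilon q,&[m]&=4(q-q_3),\label{eq:Lm}\\
\cL\alpha&=-m\alpha-\epsilon\tr A\Delta^2,&[\alpha]&\le4Y,\label{eq:La}\\
\cL Y&=-2mY+2\alpha^2-2\alpha\tr A\Delta^2+\OO(Y),&[Y]&\le16Y^2,\label{eq:LY}\\
\cL\cE&=-\alpha^2-\epsilon Y,&[\cE]&\le4m .\label{eq:LE}
\end{align}
The error term in \eqref{eq:LY} is $-2\epsilon\tr(A\Delta A\Delta^2)+2\epsilon\tr(DAD\,Z^*\wt DA\wt DZ)$, and each of these traces is at most $Y$ in modulus. For $\beta=4$, the matrix $J^\top Z$ is antisymmetric, so the eigenvalues of $\Delta$ come in pairs and $q\le m^2/2$. Thus $\cL m\le-m^2/2$ in both classes.

\begin{lemma}\label{lem:decay}
For every $j\ge2$, there are constants $C_j,c_j>0$ depending only on $j$ such that
\[
\|m_t\|_j\le\frac{C_je^{-c_jt}}{t+(1+m_0)^{-1}} .
\]
Moreover, $Z_t$ converges almost surely, and $Z_\infty$ has the law of $\cM_{Z_0}(U)$.
\end{lemma}
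\begin{proof}
By \eqref{eq:Lm}, $\cL m^j\le-\frac j2m^{j+1}+2j(j-1)m^{j-1}$. So $v=\|m_t\|_j$ satisfies $v'\le-v^2/2+2(j-1)$. This proves the bound for $t\le1$, and it shows that $\|m_t\|_j\le C_j$ for $t\ge1$.

For the exponential decay, put $Q=m^{3/2}+qm^{-3/2}$. We have $q_3\le qm$ and $q\le m^2$. Treating $m\le1/2$ and $m>1/2$ separately, we get
\[
\cL\sqrt m\le-\frac{m^{3/2}}4-\frac{q-q_3}{2m^{3/2}}\le-\frac Q{12}.
\]
Taking $A=1$ in \eqref{eq:LY} gives $\cL q=2m^2-4mq+\OO(q)$ and $[q]\le16q^2$. Consequently,
\[
\cL(qm^{-3/2})=2\sqrt m+\OO(Q).
\]
For a small absolute constant $\delta>0$, the function $\Upsilon=\sqrt m-\delta qm^{-3/2}$ therefore satisfies $\cL\Upsilon\le-2\delta\Upsilon$ and $\Upsilon\ge\sqrt m/2$. Hence $\E\sqrt{m_t}\le Ce^{-2\delta t}$ for $t\ge1$. Interpolating with the bound on $\|m_t\|_{2j}$ proves the first claim.

The bounded martingale $Z_t$ converges, and its limit is unitary because $m_t\to0$. If $Z_0=0$, then the law of the flow is invariant under $Z\mapsto O^\#ZO$, so the limit is circular. For general $Z_0$, let $X_t$ be the flow started at $0$, and put $Z_t=\cM_{Z_0}(X_t)$. Since $\cM_{Z_0}$ is holomorphic, $\dd Z=K^\#\,\dd X\,K$ with $K=(1+Z_0^*X)^{-1}D_0$. We also have $1-Z^*Z=K^*(1-X^*X)K$. Thus $\dd Z=\wt D\,O^\#\dd B\,O\,D$ with a unitary process $O$, and $Z$ solves \eqref{eq:flow} in law.
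\end{proof}

\subsection{Proof of Lemma \ref{lem:series}(b) for $\beta=1$ and of (c)}
Take $A=P_L-p$ with $p=a/m_0$. Since $Z_0$ commutes with $A$, we have
\[
\alpha_0=0,\qquad\cE_0=\frac{ab}{m_0},\qquad Y_0=\frac{b^2h_a+a^2h_b}{m_0^2}.
\]
Since $Z_\infty$ is unitary, $\cE_\infty=\frac12\|AZ_\infty-Z_\infty A\|_\HS^2=g'$. By \eqref{eq:LE},
\begin{equation}\label{eq:exact}
\E g'=\frac{ab}{m_0}-\E\int_0^\infty(\alpha^2+\epsilon Y)\,\dd t .
\end{equation}
This proves (b) for $\beta=1$. From now on, $\beta=4$.

\medskip\noindent\textbf{The mean.}
Put $w=1+m$. For $s\in\{1,3/2\}$, we have $\cL w^{-s}=(sm+\OO(1))w^{-s}$ and $[\log w]\le4$. Put $\mathcal R=\alpha^2+Y+|\alpha|\sqrt{Ym}$. By \eqref{eq:La} and \eqref{eq:LY},
\[
\cL(\alpha^2w^{-1})=-\alpha^2+\OO(\mathcal Rw^{-1}),\qquad\cL(Yw^{-s})=(s-2)Yw^{1-s}+\OO(\mathcal Rw^{-s}).
\]
Define $\Xi=\alpha^2w^{-1}+Yw^{-3/2}$, and note that $w\Xi=\alpha^2+Yw^{-1/2}$. Then $\mathcal R/w\le Cw^{-1/4}\cdot w\Xi$. Treating large and bounded $w$ separately, we obtain
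\[
\cL\Xi\le-\tfrac14w\Xi+C\Xi,\qquad\cL(Y/w)=-Y+\OO(w\Xi).
\]
Since $\Xi_0\le w_0^{-1/2}$, the first inequality gives, for every $t_1\ge1$,
\[
\E\int_0^{t_1}w\Xi\,\dd t\le Ce^{Ct_1}w_0^{-1/2}.
\]
The second relation, together with $\alpha^2\le w\Xi$ and $Y\le m$, then gives
\[
\E\int_0^{t_1}(Y-\alpha^2)\,\dd t=\frac{Y_0}{w_0}+\OO\big(\E m_{t_1}+e^{Ct_1}w_0^{-1/2}\big).
\]
By Lemma \ref{lem:decay}, both $\E m_{t_1}$ and the part of \eqref{eq:exact} with $t>t_1$ are $\OO(e^{-ct_1})$. Choosing $t_1=1+c'\log w_0$ with a small constant $c'$ proves \eqref{eq:mean}.

\medskip\noindent\textbf{The fluctuation.}
Put $\fl_0=\log(2+m_0)$. Lemma \ref{lem:decay} gives $\int_0^\infty\|m_t\|_j\,\dd t\le C_j\fl_0$. By \eqref{eq:La},
\[
\cL\alpha^8\le m\big(-8\alpha^8+8|\alpha|^7+C\alpha^6\big)\le Cm ,
\]
so $\E\alpha_t^8\le C\fl_0$ for all $t$. We use this bound for $t\le1$, and $|\alpha|\le m$ for $t>1$. It follows that
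\[
\Big\|\int_0^\infty(\alpha^2+Y)\,\dd t\Big\|_4\le C\fl_0 .
\]
By \eqref{eq:LE} and the Burkholder--Davis--Gundy inequality, the martingale part of $\cE_\infty-\cE_0$ has $L^4$ norm at most $C\fl_0^{1/2}$. This proves \eqref{eq:fluct}.

\medskip\noindent\textbf{The second moment of the transmission eigenvalues.}
Let $\mathcal J=\tr[(AZ^*AZ)^2]$. Each of the four It\^o terms of $\mathcal J$ contains $\dd Z\,A\,\dd Z^*$ or $\dd Z^*A\,\dd Z$, multiplied by a contraction. By \eqref{eq:ito}, $|\cL\mathcal J|\le4m(|\alpha|+1)$. Hence $\E\mathcal J_\infty=\mathcal J_0+\OO(\fl_0^2)$. Initially,
\[
\mathcal J_0=\tr A^4+(1-p)^4(h_a-2a)+p^4(h_b-2b).
\]
The projection $P'=Z_\infty^*P_LZ_\infty$ satisfies $\tr P_LP'=\tr P_L-g'$ and $\tr[(P_LP')^2]=\tr P_L-2g'+h'$. Expanding $\mathcal J_\infty$ therefore gives
\[
\mathcal J_\infty=\tr A^4-2(1-2p+2p^2)\,g'+h' .
\]
Substituting $\E g'=ab/m_0+\OO(1)$, $a=pm_0$ and $b=(1-p)m_0$ proves \eqref{eq:fano}. \qed

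\subsection{Proof of Lemma \ref{lem:series}(d)}
Let $v$ be a unit vector, and let $\Pi_v$ project onto the hyperplane $(J\bar v)^\perp$. Since $J^\top U$ is antisymmetric, $Uv$ lies in this hyperplane. By invariance under the unitary matrices that fix $v$, it is uniform on the unit sphere there. A coordinate $\zeta_1$ of such a uniform vector satisfies $\E\log|\zeta_1|^2\ge-\log M-1$. By concavity of the logarithm, every matrix $X$ therefore satisfies
\begin{equation}\label{eq:sphere}
\E\log\|XUv\|^2\ge\log\|X\Pi_v\|_\HS^2-\log M-1 .
\end{equation}

Replace $U$ by $zU$ in \eqref{eq:t} and divide by $z$. The logarithm of the norm of the result is subharmonic in $z$, so
\[
\E\log g'\ge\E\log\|P_R\wt D_0UD_0P_L\|_\HS^2 .
\]
Expand the right side in an eigenbasis of $D_0P_L$. If $v=P_Lv$, then $P_R\wt D_0\Pi_v=P_R\wt D_0$. So concavity and \eqref{eq:sphere} give \eqref{eq:logg}.

The same argument applies to $\Phi=\phi+I\wt DU(1+Z^*U)^{-1}v$, for any $Z\in\fM$ with $\|Z\|<1$ and any vectors $\phi$ and $v$. Let $P$ be an orthogonal projection with $P\phi=0$. Applying subharmonicity to $\Phi(z)$ and to $P\Phi(z)/z$, we get
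\begin{align}
\E\log\|\Phi\|^2&\ge\log\|\phi\|^2,\label{eq:B1}\\
\E\log\|\Phi\|^2&\ge\log\|v\|^2+\log\|PI\wt D\Pi_v\|_\HS^2-\log M-1 .\label{eq:B2}
\end{align}

Let $K\ge4$ be a large absolute constant. Suppose first that $m_0\le K$. Apply \eqref{eq:B1} and \eqref{eq:B2} to \eqref{eq:Phi}, with $P=IP_RI^*$. The Hilbert--Schmidt norm in \eqref{eq:B2} then equals $\sqrt b$. One of $\|\phi_0\|^2$ and $\|\phi_1\|^2$ is at least $F/2$, so \eqref{eq:logF} follows.

Suppose now that $m_0>K$. Put $\xi=D_0^{-1}\phi_1$, and define
\[
\Phi_t=\phi_0+I(Z_t-Z_0)\xi,\qquad x_t=\|D_t\xi\|^2,\qquad F_t=\|\Phi_t\|^2+x_t,\qquad\rho_t=x_t/F_t .
\]
Then $F_0=F$, and $F_\infty$ has the law of $F'$. With $\zeta=I^*\phi_0-Z_0\xi$, we have
\[
F_t=\mathrm{const}+2\re\langle\zeta,Z_t\xi\rangle,\qquad F_t\ge\|Z_t^*\zeta+\xi\|^2+\|\wt D_t\zeta\|^2 .
\]
So $F_t$ is a positive martingale, and $[F]\le4\|\wt D\zeta\|^2x\le4Fx$. By \eqref{eq:dDelta}, $\cL x=-mx+\OO(x)$ and $[x]\le4x^2$. Combining these facts with \eqref{eq:Lm}, we get, as long as $m\ge K$,
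\[
\cL(\rho m^{-1/2})=\rho m^{-1/2}\big(-m/2+\OO(1)\big)\le-\rho/4 .
\]
Let $t_*$ be the first time at which $m=K$. It follows that
\[
\E\rho_{t_*}+\E\int_0^{t_*}\rho\,\dd t\le Cm_0^{-1/2}.
\]
Since $\cL\log F\ge-2\rho$, we obtain $\E\log F_{t_*}\ge\log F-Cm_0^{-1/2}$.

By the strong Markov property and Lemma \ref{lem:decay}, we can apply \eqref{eq:B1} and \eqref{eq:B2} at time $t_*$, with $\phi=\Phi_{t_*}$ and $v=D_{t_*}\xi$. If $\rho_{t_*}\le1/2$, we use \eqref{eq:B1}. Otherwise we use \eqref{eq:B2}, with $P$ the projection onto $\phi^\perp$. The squared Hilbert--Schmidt norm there is at least $K-2\ge1$. In both cases,
\[
\E[\log F_\infty\,|\,Z_{t_*}]\ge\log F_{t_*}-C\rho_{t_*}\log M .
\]
Hence $\E\log F'\ge\log F-Cm_0^{-1/2}\log M$, which implies \eqref{eq:logF}. \qed

\appendix
\section{Proof of Lemma \ref{lem:series}(b) for $\beta=2$}\label{app}

By the two-sided invariance of Haar measure, we may assume that $r=\mathrm{diag}(r_i)$ with $0\le r_i<1$. Put $x_i=r_i^2$, $\tau_i=1-x_i$, $K=U(1-rU)^{-1}$ and
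\[
N_{ij}=\tau_i\tau_j\,\E|K_{ij}|^2=\E\big|(\cM_{Z_0}(U)-Z_0)_{ij}\big|^2 .
\]
The $i$-th row and the $i$-th column of $N$ both sum to $\tau_i$. Let $A_i$ be the diagonal entries of $P_L-a/m$. Then
\[
\E g'=\frac12\sum_{i,j}N_{ij}(A_i-A_j)^2=\frac{ab}m-\sum_{i,j}N_{ij}A_iA_j .
\]
So it suffices to show that the matrix $(\E|K_{ij}|^2)$ is positive semidefinite. We use a character expansion, in the spirit of \cite{FK}.

Let $s_{p,q}$ be the Schur function of the hook with arm $p\ge0$ and leg $0\le q<M$. We use the following standard identities \cite{Mac}:
\[
\tr X^k=\sum_{p+q+1=k}(-1)^qs_{p,q}(X),\qquad
\varphi_{y,z}(X):=\frac{\det(1+yX)}{\det(1-zX)}=1+(y+z)\sum_{p,q}s_{p,q}(X)z^py^q ,
\]
\[
s_{p,q}(1)=\frac{(M+p)!}{(M-q-1)!\,p!\,q!\,(p+q+1)},\qquad
\E\big[s_{p,q}(XU)\,\overline{s_{p',q'}(X'U)}\big]=\delta_{pp'}\delta_{qq'}\frac{s_{p,q}(XX'^*)}{s_{p,q}(1)} .
\]
For a class function $\varphi$, let $\mathcal D_{ij}\varphi$ be the derivative of $\varphi(XX'^*)$ in $X_{ji}$ and $\overline{X'_{ji}}$ at $X=X'=r$. The last identity shows that $\mathcal D_{ij}s_{p,q}\ge0$. Since $K_{ij}$ is the derivative of $-\log\det(1-XU)$ in $X_{ji}$ at $X=r$, we have
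\[
\E|K_{ij}|^2=\sum_{p,q}w_{p,q}\,\mathcal D_{ij}s_{p,q},\qquad w_{p,q}=\frac{p!\,q!\,(M-q-1)!}{(M+p)!\,(p+q+1)} .
\]
By the beta integral,
\[
w_{p,q}=M\int_0^1\!\int_0^1\!\int_0^\infty(sz)^p(sy)^q\,\frac{(1-z)^{M-1}}{(1+y)^{M+1}}\,\dd y\,\dd z\,\dd s .
\]
By Tonelli's theorem, the matrix $(\E|K_{ij}|^2)$ is thus an integral of the matrices $(\mathcal D_{ij}\varphi_{y,z})$, with $y>0$ and $0<z<1$, against a positive measure.

For $i\ne j$, the variation of $X_{ji}$ and $X'_{ji}$ changes the trace of the $2\times2$ block of $XX'^*$ on $\{i,j\}$, and leaves its determinant fixed. Differentiating directly also when $i=j$, we find
\[
\frac{\mathcal D_{ij}\varphi_{y,z}}{\varphi_{y,z}(r^2)}=\frac y{(1+yx_i)(1+yx_j)}+\frac z{(1-zx_i)(1-zx_j)}+\delta_{ij}\,x_i\Big(\frac y{1+yx_i}+\frac z{1-zx_i}\Big)^2 .
\]
Each of the three terms is a positive semidefinite matrix, and $\varphi_{y,z}(r^2)>0$. This completes the proof. \qed

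\end{document}
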